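\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\Zc{\mathcal{Z}}
\def\mod{\mathrm{mod}}\def\cp{\mathrm{cap}}
\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}
\def\w{\mathsf{w}}\def\d{\partial}
\def\la{\lambda}\def\ta{\theta}\def\vt{\vartheta}\def\eps{\varepsilon}
\def\sm{\setminus}\def\ol{\overline}

\begin{document}

\title[Superlinear PLY inequalities]{Superlinear Pommerenke--Levin--Yoccoz inequalities for polynomial-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blokh, Oversteegen and Timorin proved that a polynomial-like restriction of a degree $D$ polynomial has modulus $O(1/N)$ if $N$ periodic cuts are attached to its filled Julia set. For connected Julia sets we improve this to $O(N^{-1-\eps})$ with $\eps=\eps(D)>0$. We also improve the order of the classical Pommerenke--Levin--Yoccoz inequality: a repelling fixed point of rotation number $p/q$ has multiplier within $O(q^{-4/3})$ of $e^{2\pi ip/q}$. In particular, every $p/q$-limb of the Mandelbrot set has diameter $O(q^{-4/3})$.
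\end{abstract}

\maketitle

\section{Introduction}
Standard facts used in the proofs are collected in Section \ref{s:apx}. We fix a polynomial $P$ of degree $D>1$ whose filled Julia set $K_P$ is connected, and take it monic and centered. The letters $c$, $C$ stand for positive constants depending only on $D$. The same is true of the constants implied by $\lesssim$, $\gtrsim$, $\asymp$ and by the word ``large''.

\subsection{Rays, cuts and wedges}
The B\"ottcher coordinate gives a holomorphic covering $\Psi$ of $\C\sm K_P$ by the upper half-plane, with $\Psi(\zeta+1)=\Psi(\zeta)$ and $\Psi(D\zeta)=P(\Psi(\zeta))$. The point $z=\Psi(t+iy)$ has \emph{angle} $t\in\R/\Z$, \emph{height} $y(z)=y$ and \emph{depth} $-\log_Dy$. Points of a given angle form an external ray. We put $y=0$ on $K_P$, so that $y$ is continuous and subharmonic, and write
$$F_n=\{z\mid y(z)\ge D^{-n}\}.$$

A \emph{cut} is an ordered pair of rays, of angles $t$ and $t+\ta$ with $0<\ta<1$, together with their common landing point, the \emph{vertex}. Its \emph{wedge} is the complementary component containing the rays with angles in $(t,t+\ta)$.

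\subsection{A superlinear bound for the modulus}
Let $P:U_1\to U_0$ be a polynomial-like (PL) restriction of degree $d\ge1$, with filled Julia set $K^*$.

\begin{dfn}
A finite set $\Zc$ of cuts is \emph{admissible} if $P$ permutes these cuts, their vertices lie in $K^*$, and their wedges are disjoint from $K^*$ and from each other.
\end{dfn}

The \emph{paralegal} sets of \cite{BOT} are the admissible sets with an additional univalence property, which we do not need.

\begin{thm}[{\cite[Theorem 1.4]{BOT}}]\label{t:bot}
If $\Zc$ is paralegal, then
$$\frac1{\mod(U_0\sm\ol U_1)}\ge\frac{\pi|\Zc|}{\log D}.$$
\end{thm}

Our main result raises the order of this estimate for all $d$ and $D$.

\begin{thm}\label{t:main}
If $K^*$ is connected and $\Zc$ is admissible, then
$$\frac1{\mod(U_0\sm\ol U_1)}\ge c\,|\Zc|^{1+\eps},$$
where $\eps=1/3$ for $d=1$, and $\eps=2^{-D-1}$ for $d\ge2$.
\end{thm}

For $d=1$ the set $K^*$ is a repelling fixed point, and we also control the argument of its multiplier.

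\begin{thm}\label{t:fix}
Let $a$ be a repelling fixed point of $P$ with combinatorial rotation number $p/q$, in lowest terms. Then a logarithm $L$ of $P'(a)$ satisfies
$$|L-2\pi ip/q|\le C\,q^{-4/3}.$$
\end{thm}

\subsection{Discussion}
Theorem \ref{t:fix} should be compared with the Pommerenke--Levin--Yoccoz (PLY) inequality.

\begin{thm}[\cite{Pom,Lev,Hub,Pet}]\label{t:ply}
In the setting of Theorem \ref{t:fix}, a logarithm $L$ of $P'(a)$ satisfies
$$|L-2\pi ip/q|^2\le\frac{2\log D}{q}\,\Re L.$$
\end{thm}

This gives $|L-2\pi ip/q|=O(1/q)$. For the limbs of the Mandelbrot set, Milnor \cite{Mil} conjectured the order $1/q^2$. Kapiamba \cite{Kap} proved that this is the exact order when $p/q$ has a continued fraction of bounded length, with constants depending on the length. Other estimates for limbs are given in \cite{Lev2}. We know of no earlier bound $o(1/q)$ valid for all $p/q$, even for $D=2$.

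Two later papers bound moduli from above in other settings: \cite{BLOT} treats satellite renormalizations, and \cite{BOT2} treats polynomials with disconnected Julia sets. The refinement \cite[Theorem 1.7]{BOT} of Theorem \ref{t:bot} adds terms for further accesses to the vertices. Expressed through $|\Zc|$ and $D$ alone, it is still linear.

Our results have limitations. We do not expect the exponents to be optimal, and we do not compute the constants, so the gain is for large $|\Zc|$ and $q$. Also, Theorem \ref{t:bot} allows a disconnected $K^*$, while Theorem \ref{t:main} does not.

The known proofs use only the quotient annuli at a periodic point. Our main additional tool is global (Proposition \ref{p:cap}). The complement of $O(N)$ postcritical points has hyperbolic area $O(N)$, and $N$ disjoint wedges have to share this area. From earlier work we take the quotient torus \cite{Hub,Pet} and the summation trick of \cite[Section 2.1]{BOT}, of which Lemma \ref{l:sum} is a variant.

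\subsection{Two applications}
The first one improves the bound $\log D/(\pi\mu)$ of \cite[Theorem 1.9]{BOT} for small $\mu$. It is immediate from Theorem \ref{t:main}.

\begin{thm}
If $K^*$ is connected and $\mod(U_0\sm\ol U_1)\ge\mu$, then every admissible cycle of cuts has period at most $C\mu^{-1/(1+\eps)}$.
\end{thm}

\begin{thm}
The $p/q$-limb of the Mandelbrot set has diameter at most $Cq^{-4/3}$, where $C$ is an absolute constant.
\end{thm}

\begin{proof}
If a parameter $b$ lies in the limb and is not its root, then $z^2+b$ has a repelling fixed point of rotation number $p/q$, see \cite{Hub}. Its multiplier $\la$ satisfies $b=\la/2-\la^2/4$. Apply Theorem \ref{t:fix}.
\end{proof}

\subsection{Plan of the paper}
The estimate common to both proofs is established in Section \ref{s:wedges}. Theorems \ref{t:fix} and \ref{t:main} are proved in Sections \ref{s:fix} and \ref{s:main}, respectively. Section \ref{s:apx} recalls background material.

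\section{Cycles of wedges}\label{s:wedges}
The \emph{width} of a curve family is the reciprocal of its extremal length. We write $\cp(X,Y)$ for the width of the family of all plane curves that meet both $X$ and $Y$.

Consider a cycle of cuts with pairwise disjoint wedges $W_j$, $j\in\Z/N\Z$, where $P$ takes the $j$-th cut to the next one. Let $a_j$ be the vertices, and let $t_j$, $t_j+\ta_j$ be the angles. The vertices are repelling or parabolic, so $P$ maps the germ of $W_j$ at $a_j$ homeomorphically to that of $W_{j+1}$. Since $D\ta_j\equiv\ta_{j+1}$ modulo $1$,
\begin{equation}\label{e:ang}
\ta_{j+1}\le D\ta_j,\qquad \ta_j>D^{-N},\qquad\ta_j\ne1/D.
\end{equation}
Call $W_j$ \emph{major} if $\ta_j>1/D$, and \emph{minor} otherwise. For a minor wedge, $\ta_{j+1}=D\ta_j$. Hence the cycle has a major wedge. Any family of disjoint wedges has at most $D-1$ major ones.

\subsection{Major and minor wedges}
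The \emph{lid} of $W_j$ is the arc $\ol W_j\cap\{y=\ta_j\}$. Let $Z_j$ be the Jordan curve formed by the lid, the two boundary rays below it, and $a_j$. The closed disk bounded by $Z_j$ contains $K_j=K_P\cap\ol W_j$. The set $K_j$ is a full continuum, being the nested intersection of the disks $\ol W_j\cap\{y\le h\}$. The next lemma is essentially known, cf. \cite{GM}.

\begin{lem}\label{l:major}
Let $K_j'$ be the component of $P^{-1}(K_{j+1})$ containing $a_j$. If $W_j$ is minor, then $P:W_j\to W_{j+1}$ is an isomorphism taking lid to lid, and $K'_j=K_j$. If $W_j$ is major, then $K_j'\subset K_j$, and $K'_j$ contains a preimage $a'\in W_j$ of $a_{j+1}$.
\end{lem}

\begin{proof}
The set $K_j'$ meets $\d W_j$ only at $a_j$, and it lies in $\ol W_j$ near $a_j$. Thus $K_j'\subset K_j$. If $W_j$ is minor, then for every $h>0$ the boundary of $\ol W_j\cap\{y\le h\}$ maps homeomorphically onto that of $\ol W_{j+1}\cap\{y\le Dh\}$. The argument principle gives the first claim.

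Suppose that $a_j$ is the only preimage of $a_{j+1}$ in $K_j'$. Then a small Jordan neighborhood of $K_{j+1}$ has a univalent pullback containing $K'_j$. This neighborhood contains $\ol W_{j+1}\cap\{y\le h\}$ for small $h$. The top of this set lifts to an equipotential arc of angular length $\ta_{j+1}/D$ running from $t_j$ to $t_j+\ta_j$. So $W_j$ is minor.
\end{proof}

\subsection{The area estimate}
For the segment $\sigma$ below, the obvious bound is $\cp(\sigma,F_n)\lesssim B$, see Lemma \ref{l:collar}. When $k\asymp n$, we replace $B$ by $\sqrt B$.

\begin{prop}\label{p:cap}
Let $n\ge1$ and $2\le k\le N$ be integers. Let $\sigma$ be the segment of a boundary ray of $W_j$ between depths $s$ and $s+B$, where $B\ge1$. If $D^{l-s}\le\ta_{j+l}$ for $n\le l<n+k$, then
$$\cp(\sigma,F_n)\lesssim\sqrt{B(n+k)/k}.$$
\end{prop}

\begin{proof}
Put $\delta(z)=\mathrm{dist}(z,F_n)$. For a finite set $X$, let $\rho_X$ be the hyperbolic density of $\C\sm X$. Let $Y=\{\Psi((m+i)D^{-n})\mid m\in\Z\}$. We claim that
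\begin{equation}\label{e:rho}
\rho_Y(z)\gtrsim1/\delta(z)\qquad\text{if }y(z)\le D^{-n-1}.
\end{equation}
The set $Y$ divides $\d F_n$ into $D^n$ arcs. By the Koebe theorem, the diameter of each arc is comparable to the distance between its endpoints, and is at most $C$ times its distance to $z$. Hence some $v\in Y$ has $|v-z|\asymp\delta(z)$. Since $\d F_n$ surrounds $z$, we also get $\mathrm{diam}\,Y\ge2c\delta(z)$. Moving along $\d F_n$ from $v$, let $v'$ be the first point of $Y$ with $|v'-v|\ge c\delta(z)$. The preceding point of $Y$ is at distance $\lesssim\delta(z)$ from $z$, hence so is $v'$. All sides of the triangle $z,v,v'$ are thus comparable to $\delta(z)$, and $\rho_Y\ge\rho_{\{v,v'\}}$ gives \eqref{e:rho}.

Let $X$ consist of the first $n+k$ images of all critical points and of the points $\Psi(iD^m)$, $0\le m<k$. The hyperbolic area of $\C\sm X$ is at most $2\pi D(n+k)$. For $n\le l<n+k$, the map $P^l$ is a covering over $\C\sm X$, and $Y\subset P^{-l}(X)$. Therefore $(P^l)^*\rho_X\ge\rho_Y$.

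Assume that $\sigma$ has angle $t_j$; the other case is symmetric. Set
$$V=\{\Psi(t_j+x+iy)\mid 0<x<y<D^{-s}\}.$$
By the hypothesis, $D^{-s}<D^{-n-1}$, and $P^l$ maps $V$ injectively into $W_{j+l}$ for $n\le l<n+k$. These $k$ wedges are disjoint, so
\begin{equation}\label{e:area}
k\iint_V\delta^{-2}\lesssim\sum_l\iint_{P^l(V)}\rho_X^2\lesssim n+k.
\end{equation}

For $0\le m<\lceil B\rceil$, let $r_m$ and $\delta_m$ be the values of $y|\Psi'|$ and $\delta$ at the point of $\sigma$ of depth $s+m$. By the Koebe theorem, $y|\Psi'|\lesssim\delta$ on $V\cup\sigma$. Consequently $y|\Psi'|\asymp r_m$ and $\delta\asymp\delta_m$ on the part of $V\cup\sigma$ between depths $s+m$ and $s+m+1$. This part has area $\asymp r_m^2$. By \eqref{e:area} and the Cauchy--Schwarz inequality,
$$\Lambda:=\int_\sigma\frac{|dz|}{\delta}\lesssim\sum_m\frac{r_m}{\delta_m}\lesssim\sqrt{B(n+k)/k}.$$
Finally, $\sigma$ is covered by at most $1+10\Lambda$ disks with centers $z\in\sigma$ and radii $\delta(z)/2$. The curves joining one such disk to $F_n$ have width at most $2\pi/\log2$.
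\end{proof}

\section{Proof of Theorem \ref{t:fix}}\label{s:fix}
Let $\la=P'(a)$, and let $L$ be the logarithm specified in Section \ref{ss:torus}. Put $\w=2\pi/\Re L$. Theorem \ref{t:ply} gives $\w\gtrsim q$, and it gives the desired bound if $q$ is bounded or if $\w\ge q^{5/3}$. So we assume that $q$ is large and $\w\le q^{5/3}$. Then
$$A:=\lceil\sqrt{q\w}\,\rceil\quad\text{satisfies}\quad q\lesssim A\lesssim q^{4/3}.$$

One cycle of rays landing at $a$ divides the plane into a cycle of $N=q$ wedges $W_j$. Their germs at $a$ project to one annulus in the quotient torus. Denote its modulus by $1/\tau$. In the flat metric, the torus has area $2\pi\Re L$, and closed curves going around the annulus have length at least $|qL-2\pi ip|$. Hence
$$\tau\ge\frac{|qL-2\pi ip|^2}{2\pi\Re L}\ge\frac{q^2}{2\pi}\,|L-2\pi ip/q|.$$
It is enough to prove that
\begin{equation}\label{e:goal}
\tau\lesssim q^{2/3},
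\end{equation}
and we may assume that $\tau\ge1$.

\subsection{The linearizing map}
Let $\psi$ be a nonconstant entire function with $\psi(0)=a$ and $\psi(\la z)=P(\psi(z))$. Put $h(z)=-\log|z|/\log|\la|$, and let $B_s$ be the closed disk $\{h\ge s\}$. Rescale $z$ so that the maximum of $y\circ\psi$ on $B_0$ is $1$. Then its maximum on $B_n$ is $D^{-n}$ for every integer $n$.

\begin{lem}\label{l:inj}
The map $\psi$ is injective on $B_q$.
\end{lem}

\begin{proof}
We have $|\psi|\le C$ on $B_0$, hence $|\psi'|\lesssim\w$ on $B_1$. Take $z\in\d B_0$ with $y(\psi(z))=1$, and put $e_j=|\la|^j|\psi(\la^{-j}z)-a|$. Then $e_0\ge c$ and $e_j\to|\psi'(0)|$. Taylor's formula for $P$ gives $e_{j-1}\le e_j+C|\la|^{-j}e_j^2$, whence $1/e_j\le1/e_{j-1}+C|\la|^{-j}$. Summing over $j$, we obtain $|\psi'(0)|\gtrsim1/\w$.

Suppose that $\psi(z_0)=\psi(\kappa z_0)$, where $0\ne z_0\in B_q$, $|\kappa|\le1$ and $\kappa\ne1$. The function
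$$f(z)=\frac{\psi(z)-\psi(\kappa z)}{(1-\kappa)z}$$
satisfies $f(0)=\psi'(0)$ and $|f|\lesssim\w$ on $B_1$. It vanishes at $\la^jz_0$ for all $j\ge0$. Jensen's formula on $B_1$ yields
$$\frac{\pi q(q-1)}{\w}=\sum_{j=0}^{q-1}(q-1-j)\log|\la|\le\log(C\w^2).$$
This is false for large $q$, since $\w\le q^{5/3}$.
\end{proof}

\begin{lem}\label{l:deep}
Either \eqref{e:goal} holds, or there is a constant $C_0$ such that all points of depth at least $C_0A$ on the chosen rays belong to $\psi(B_{q+A})$.
\end{lem}

\begin{proof}
Lift the germs of the rays and wedges by $\psi$ near $0$, and extend the lifts invariantly under multiplication by $\la^q$. A lifted wedge is conformally a horizontal strip of height $1$, on which $\la^q$ acts as the translation by $\tau$.

A segment of a chosen ray between depths $s$ and $s+q$ has hyperbolic length $q\log D$. If $s$ is big enough, its collar (Section \ref{ss:width}) projects to the torus at most two-to-one, because deep collars on distinct rays of the cycle are disjoint. The torus has area $4\pi^2/\w$. The mean value inequality for the derivative of the projection and the Cauchy--Schwarz inequality show that the projected segment has flat length $\lesssim\sqrt{q/\w}$. The flat gradient of $h$ has norm $\w/2\pi$, so $h$ oscillates by $\lesssim A$ on every period of a lifted ray. The function
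$$\Delta=\mathrm{depth}\circ\psi-h$$
on the union of the lifted rays is invariant under $\la$. Thus its total oscillation is $\lesssim A$.

Since $\tau\ge1$, some vertical segment of the strip has flat length $\lesssim\w^{-1/2}$. Its images under the powers of $\la$ cut the lifted wedges into rectangles of size $\tau\times1$. By the maximum principle, $h$ oscillates by at most $C_1A$ on each rectangle.

Put $n=q+\lceil2C_1A\rceil$. Some closed rectangle $\Pi$ contains a point with $h=n$ and $y\circ\psi=D^{-n}$. The next rectangle $\Pi'=\la^q\Pi$ and all the preceding ones lie in $B_q$.

Suppose that $\min\Delta\ge n+2q$. Then the horizontal sides of all these rectangles map to depths at least $n+2q$. By the maximum principle for $y\circ\psi$, the image of each vertical segment of $\Pi'$ meets $F_n$. Let $\sigma$ be the image of a horizontal side of $\Pi'$. Lemma \ref{l:inj}, \eqref{e:ang} and Proposition \ref{p:cap} with $B=k=q$ give
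$$\tau\le\cp(\sigma,F_n)\lesssim\sqrt{n+q}\lesssim\sqrt A\lesssim q^{2/3}.$$
Otherwise $\Delta\le CA$ everywhere, which is the second alternative.
\end{proof}

From now on we assume the second alternative, with $C_0A\ge3q+1$.

\subsection{Necks of major wedges}
Let $\phi_j$ map $W_j$ conformally onto the strip $\{0<\Im\zeta<1\}$, sending $a$ to $-\infty$ and $\infty$ to $+\infty$. Call $\Re\phi_j$ the \emph{level}, and normalize $\phi_j$ so that the minimal level on the lid is $0$. The maximal level on the lid is then at most a constant $C_2$. To see this, reflect $\phi_j\circ\Psi$ in the two boundary rays and apply the Schwarz lemma. Put
$$\ell_j=-\min\{\Re\phi_j(z)\mid z\in\ol W_j,\ y(z)\ge\ta_{j+1}/D\}\ge0.$$

\begin{lem}\label{l:necks}
We have $\tau\le\sum(\ell_j+C_2)$, the sum being over major wedges.
\end{lem}

\begin{proof}
By the reflection principle in the coordinates $e^{\pi\phi_j}$, there are real numbers $\tau_j$ with $\phi_{j+1}\circ P=\phi_j+\tau_j+o(1)$ at $a$. The same argument applies to $\psi$ on a lifted wedge, so $\sum_j\tau_j=\tau$. For minor wedges, $\tau_j=0$ by Lemma \ref{l:major}.

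Let $W_j$ be major. The horizontal segments of $W_{j+1}$ between levels $-X+\tau_j$ and $C_2$ have extremal length $X-\tau_j+C_2$. Discard the finitely many that contain critical values, and lift the others starting with the local inverse of $P$ at $a$. The lifts are disjoint, lie in $W_j$, and have the same extremal length. They start at level $-X+o(1)$ as $X\to\infty$. They end at height at least $\ta_{j+1}/D$, hence at level at least $-\ell_j$. Therefore $X-\ell_j\le X-\tau_j+C_2+o(1)$, that is, $\tau_j\le\ell_j+C_2$.
\end{proof}

The next proposition completes the proof of \eqref{e:goal} and of Theorem \ref{t:fix}.

\begin{prop}
If $W_j$ is major, then $\ell_j\lesssim q^{2/3}$.
\end{prop}

\begin{proof}
For $-\ell_j\le x<0$, let $\gamma_x$ be the closed crosscut of $W_j$ at level $x$, and let $H(x)$ be the maximal height on it. An external ray followed upward from a point of $\gamma_x$ crosses all later crosscuts. Thus $H$ is nondecreasing, and $\ta_{j+1}/D\le H\le\ta_j$.

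If $y_1\le H\le y_2\le\ta_j$ on a closed interval of levels, then this interval has length $\lesssim1+\log(y_2/y_1)$. Indeed, all its crosscuts meet a single ray segment between heights $y_1$ and $y_2$. They leave the collar of this segment, whose angular size is less than $\ta_j$, and Lemma \ref{l:collar} applies.

Write $\ta_{j+1}=D^{-s}$, so that $s\le q$. Put $k=\lceil q^{2/3}\rceil$ and $n=\lfloor s\rfloor-k$. By the last paragraph, the levels with $H\le D^{-n-1}$ or $H\ge D^{-k-1}$ have total length $\lesssim k$. Let $E$ be the set of the remaining levels. We may assume that it is nonempty, so $n>k$. For $x\in E$, the curve $P(\gamma_x)$ meets $F_n$ and misses $F_k$. The length of $E$ is at most $D$ times the width of the family of these curves. We split the family in two, using the set
$$Z=Z_{j+1}\cup\psi(B_{q+A}).$$

\emph{Curves meeting $Z$.} They have width at most $\cp(Z,F_n)$. By Lemma \ref{l:deep}, the following sets cover $Z$.
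\begin{itemize}
\item The lid of $W_{j+1}$. It contributes $\lesssim1$ by Lemma \ref{l:collar}.
\item The two rays of $W_{j+1}$ between depths $s$ and $3q$. Since $\ta_{j+1+l}=D^{l-s}$ for $l<\lfloor s\rfloor=n+k$, they contribute $\lesssim q/\sqrt k$ by Proposition \ref{p:cap}.
\item The same rays between depths $3q$ and $C_0A$. They contribute $\lesssim\sqrt A$, by \eqref{e:ang} and Proposition \ref{p:cap} with $q$ in place of $k$.
\item The set $\psi(B_{q+A})$. As $n<q$, it is separated from $F_n$ by the annulus $\psi(B_q\sm B_{q+A})$. So it contributes at most $\w/A\le q^{1/3}$.
\end{itemize}
Each contribution is $\lesssim q^{2/3}$.

\emph{Curves missing $Z$.} Such a curve $P(\gamma_x)$ lies outside $Z_{j+1}$, because it meets $F_n$. So $\gamma_x$ misses the continuum $K'_j$ of Lemma \ref{l:major}, and separates a preimage $a'\in W_j$ of $a$ from infinity in $W_j$. Every ray landing at $a$ has a preimage landing at $a'$, and this preimage must cross $\gamma_x$. Hence $P(\gamma_x)$ meets all $q$ rays of the cycle, necessarily between depths $k$ and $C_0A$.

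By \eqref{e:ang}, we have $\ta_{j-l}>D^{-k}$ for $0\le l<k$. The angles $t_{j-l}$ are therefore at least $D^{-k}$ apart, and the segments of these $k$ rays between depths $k$ and $C_0A$ have disjoint collars. The union of the collars has hyperbolic area $\lesssim kA$, and each of our curves has hyperbolic length $\gtrsim k$ in it. So these curves have width $\lesssim A/k\lesssim q^{2/3}$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}
Every cycle in $\Zc$ has a major wedge. So there is a cycle of period $N\ge|\Zc|/(D-1)$, for which we use the notation of Section \ref{s:wedges}.

If $d=1$, then $K^*$ is a repelling fixed point whose rotation number has denominator $N$. By Section \ref{ss:torus} and Theorem \ref{t:fix},
$$2\pi\,\mod(U_0\sm\ol U_1)\le\Re L\lesssim N^{-4/3}.$$
From now on let $d\ge2$, and put
$$\w=\max\{N,\ 1/\mod(U_0\sm\ol U_1)\}.$$
A \emph{spoke} is an external ray landing in $K^*$. We use the domains $U_n$ and the coordinate $\vt$ on spokes described in Section \ref{ss:pl}. Both rays of $W_j$ have the same coordinate $\vt_j$.

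\subsection{Arches}
Let $\chi$ be the continuous function that equals $1$ on $\ol U_1$, vanishes outside $U_0$, and is harmonic in between. Its Dirichlet integral is at most $\w$. In the metric $|\nabla\chi||dz|$, the annulus $U_0\sm\ol U_1$ is a flat cylinder of height $1$. It is foliated by the circles $S_\xi=\{\chi=\xi\}$, of length at most $\w$.

Follow each spoke from $K^*$ until it first meets $S_\xi$. These tails are disjoint, and their endpoints have the same cyclic order as the angles. So an open interval $I$ of angles bounded by two spokes determines a closed arc $S_\xi(I)$. This arc, the two tails and $K^*$ bound a domain $\Omega_\xi(I)\subset U_0$, which contains the interiors of the tails with angles in $I$.

An \emph{arch} over an interval $[t,t']$ bounded by spokes is a path of the following form. It goes up one of the two spokes from $K^*$, then along an equipotential over $[t,t']$, and then down the other spoke to $K^*$. For example, $Z_j$ is an arch. We say that an interval \emph{spans} $W_j$ if it contains $[t_j,t_j+\ta_j]$.

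\begin{lem}\label{l:long}
An arch over an interval spanning $W_j$ leaves $U_0$. If an open interval $I$ bounded by spokes spans $W_j$, then $S_\xi(I)$ meets $K_P$.
\end{lem}

\begin{proof}
First, no $K_j$ lies in $U_0$. Indeed, if $K_{j+1}\subset U_0$, then $K_j'\subset U_1$. All preimages of $a_{j+1}$ in $U_1$ belong to $K^*$, which misses $W_j$. By Lemma \ref{l:major}, the wedge $W_j$ is minor and $K_j\subset U_0$. By induction all wedges are minor, which is impossible.

The union of the arch and $K^*$ separates $K_j\sm\{a_j\}$ from infinity, so it does not lie in the Jordan disk $U_0$. If $K_j$ missed $S_\xi(I)$, then its intersection with $\Omega_\xi(I)\cup\{a_j\}$ would be open and closed in $K_j$. This would give $K_j\subset U_0$.
\end{proof}

\begin{lem}\label{l:sum}
Let $\sigma$ be an arch leaving $U_0$, and let $\sigma^*$ be its part between the first exits from $U_M$ and from $U_0$. Let $I_0,\dots,I_{M-1}$ be open intervals bounded by spokes, such that no angle belongs to more than $m$ of them and $I_l$ contains all angles of $P^l(\sigma)$. Let $F$ be a closed set such that every arc $S_\xi(I_l)$ has a point $z$ with $P^{-l}(z)\subset F$. Then
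$$M^2\le m\,\w\,\cp(\sigma^*,F).$$
\end{lem}

\begin{proof}
Pull the flat metric back to the annuli $U_l\sm\ol U_{l+1}$, $0\le l<M$. Let $S^l_\xi$ be the pullback of $S_\xi$ in the $l$-th annulus. The first point of $\sigma$ on $S_\xi^l$ belongs to $\sigma^*$. It maps into $S_\xi(I_l)$, since $P^l(\sigma)$ starts in $\Omega_\xi(I_l)$ and does not meet the two bounding spokes. Lifting a subarc of $S_\xi(I_l)$, we get an arc of $S^l_\xi$ that joins $\sigma^*$ to $F$ and has length at most $|S_\xi(I_l)|$.

Consider a metric in which all curves from $\sigma^*$ to $F$ have length at least $1$. By the Cauchy--Schwarz inequality, its area is at least
$$\int_0^1\sum_l\frac{d\xi}{|S_\xi(I_l)|}\ge\int_0^1\frac{M^2\,d\xi}{\sum_l|S_\xi(I_l)|}\ge\frac{M^2}{m\w}.\qedhere$$
\end{proof}

\begin{lem}\label{l:Z}
Let $1\le M\le N$. For a suitable direction of the arch $\sigma=Z_j$, the path $\sigma^*$ lies in the union of the lid and a segment of a boundary ray of $W_j$ between depths $s$ and $s+N$, where $D^{-s}\le\ta_j$.
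\end{lem}

\begin{proof}
If one of the two rays leaves $U_0$ below the lid, start with this ray and let $s$ be the depth of its first exit. Otherwise let $s$ be the depth of the lid. The starting ray is fixed by $P^N$ and lies in $U_0$ at depths greater than $s$. So it lies in $U_N\subset U_M$ at depths greater than $s+N$.
\end{proof}

Every circle $S_\xi$ meets both $K_P$ and the path $\sigma^*$ of Lemma \ref{l:Z}. Hence $\mod(U_0\sm\ol U_1)\lesssim N$ by Lemma \ref{l:collar}, which proves Theorem \ref{t:main} for bounded $N$. For large $N$ it suffices to show that
\begin{equation}\label{e:goal2}
\w\gtrsim N^{1+2^{-D-1}}.
\end{equation}
So we assume that $N$ is large and $\w\le N^{5/4}$.

\subsection{Spokes with long tails}
The count of preimages in the next proof is the one behind the dimension $\log d/\log D$ studied in \cite{BOT2}.

\begin{lem}\label{l:spoke}
There are a nonperiodic spoke $R_*$ and an integer $0\le s_0\lesssim\log N$ such that $R_*$ lies in $U_0$ at all depths at least $s_0$.
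\end{lem}

\begin{proof}
A \emph{box of rank} $k\ge0$ is the $\Psi$-image of
$$[mD^{-k},(m+1)D^{-k})\times[D^{-k-1},D^{-k}].$$
Let $\omega_Q$ be the oscillation of $\chi$ on a box $Q$. The sets $\{\chi\ge\xi\}$ are connected and contain $K^*$, and the sets $\{\chi\le\xi\}$ are connected and unbounded. So $\chi$ obeys the maximum and minimum principles on closed Jordan disks in $\C\sm K_P$. Cover each box by a bounded number of disks that are round in the coordinate $\Psi^{-1}$ and have a small fixed hyperbolic radius. Lemma \ref{l:osc} then gives $\sum_Q\omega_Q^2\lesssim\w$.

Since $d\ge2$, there is a nonperiodic spoke $R$. It lies in $U_0$ at depths at least some integer $r\ge0$. Consider the $d^n$ spokes mapped to $R$ by $P^n$, where $n\ge1$. On each of them $\chi=1$ at depths at least $n+r$. Let $f_Q$ be the proportion of them that meet $Q$. If $Q$ has rank $k\le n$, then $P^k$ sends these injectively to a set of $d^{n-k}$ spokes. Thus $f_Q\le d^{-\min(k,n)}$ for every rank $k$, while the $f_Q$ of a given rank sum to $1$.

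Suppose that each of the $d^n$ spokes has a point outside $U_0$ at depth at least $s_0$. Along each of them, the numbers $\omega_Q$ with ranks in $[s_0,n+r)$ sum to at least $1$. Averaging and using the Cauchy--Schwarz inequality, we get
$$1\le\Big(\sum f_Q\omega_Q\Big)^2\lesssim\w\,(d^{-s_0}+rd^{-n}).$$
This fails if $s_0=\lceil C\log N\rceil$ and $n$ is big enough.
\end{proof}

Let $\mathcal H_n$ be the set of spokes mapped to $R_*$ by $P^n$. They are nonperiodic, and they lie in $U_n$ at depths at least $n+s_0$. Their coordinates $\vt$ are $d^n$ equally spaced points.

\subsection{A nearby cycle of small period}
\begin{lem}\label{l:near}
There are an integer $M\gtrsim N$, an index $l$, and a point $\beta\in\R/\Z$ of exact period $p\lesssim\w/\sqrt N$ under multiplication by $d$, such that $0<|\vt_l-\beta|\le d^{-M}$.
\end{lem}

\begin{proof}
Relabel the wedges so that $W_0,\dots,W_{T-1}$ are minor, where $T\ge N/(D-1)-1$. Then $\ta_l=D^l\ta_0$ for $l\le T$. Put $M=\lfloor T/4\rfloor$; since $N$ is large, $M\ge s_0$. Take $\sigma=Z_0$ as in Lemma \ref{l:Z}. Proposition \ref{p:cap} with $n=3M$, $k=M$, $B=N$, together with Lemma \ref{l:collar} for the lid, gives $\cp(\sigma^*,F_{3M})\lesssim\sqrt N$.

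For $l<M$, let $I_l$ be the interval between consecutive spokes of $\mathcal H_M$ that spans $W_l$. The endpoints of $S_\xi(I_l)$ lie on these spokes and outside $U_M$, hence in $F_{2M}$. Their $P^l$-preimages lie in $F_{3M}$. Let $m$ be the largest number of coinciding intervals $I_l$. By Lemma \ref{l:sum},
$$m\gtrsim N^{3/2}/\w\ge N^{1/4}.$$
So $I_l=I_{l+p'}$ for some $l$ and some $0<p'\le M/(m-1)\lesssim\w/\sqrt N$. This means that $|d^{p'}\vt_l-\vt_l|\le d^{-M}$ in $\R/\Z$. Hence $\vt_l$ is within $d^{-M}$ of a point $\beta$ whose period divides $p'$. Finally, $\vt_l\ne\beta$, since $\vt_l$ has exact period $N>p'$.
\end{proof}

\subsection{End of the proof}
Relabel the wedges so that $\vt_0=\beta+e$ with $0<|e|\le d^{-M}$. Assume that $e>0$; the other case is symmetric. Define the integer $b>M$ by $d^{-b}<e\le d^{1-b}$, and put $J=b-2p-2$. As $p\lesssim N^{3/4}$, we have $J>0$.

For $0\le j\le J$, consider the arcs
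$$\alpha_j=(\vt_j,\vt_{j+p})=d^j\beta+(d^je,\,d^{j+p}e).$$
The arc $\alpha_j$ is longer than $d^{j-b}$. These arcs are pairwise disjoint, because $d^{j+p}e\le d^{-p-1}$, while distinct points in the cycle of $\beta$ are more than $d^{-p}$ apart. Therefore the intervals of angles $(t_j,t_{j+p})$ are pairwise disjoint as well. None has length $1/D$, since $t_{j+1}\ne t_{j+1+p}$.

Call $j$ \emph{exceptional} if $(t_j,t_{j+p})$ is longer than $1/D$. There are at most $D-1$ exceptional indices. For any other $j$, multiplication by $D$ maps $(t_j,t_{j+p})$ bijectively to $(t_{j+1},t_{j+1+p})$. Put
$$u(j)=b-j+s_0\ge2p+2.$$

\begin{lem}\label{l:step}
If $0\le j\le j'\le J$, and no index in $[j,j')$ is exceptional, then $j'-j\le p+C\sqrt{\w\,u(j')}$.
\end{lem}

\begin{proof}
We may assume that $M'=j'-j-p\ge1$. For $0\le l\le M'$, put $I_l=(t_{j+l},t_{j+l+2p})$. Multiplication by $D^l$ maps $I_0$ bijectively onto $I_l$, so $|I_0|\le D^{-M'}$. No angle belongs to more than two of these intervals. Moreover $I_l$ spans $W_{j+l+p}$, so $S_\xi(I_l)$ meets $K_P$ by Lemma \ref{l:long}.

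Choose two spokes of $\mathcal H_{b-j}$ with coordinates in $\alpha_j$ and $\alpha_{j+p}$. They bound a subinterval of $I_0$ that spans $W_{j+p}$. Let $\sigma$ be the arch over it whose top is at depth $M'$. By Lemma \ref{l:long}, it leaves $U_0$. Both spokes lie in $U_{b-j}\subset U_{M'}$ at depths at least $u(j)$, and the top has hyperbolic length at most $1$. So the hyperbolic length of $\sigma^*$ is
$$\lesssim u(j)-M'+1=u(j')+p+1\lesssim u(j').$$
Lemma \ref{l:sum} with $F=K_P$ and Lemma \ref{l:collar} give $(M')^2\lesssim\w\,u(j')$.
\end{proof}

Put $v(j)=u(j)/\w$. By Lemmas \ref{l:spoke} and \ref{l:near}, $v(J)\lesssim N^{-1/2}$. Cutting after each exceptional index, we divide $\{0,\dots,J\}$ into at most $D$ blocks. For a block $[j,j']$, Lemma \ref{l:step} gives
$$v(j)\le2v(j')+C\sqrt{v(j')}.$$
Also $v(j-1)\le2v(j)$. Going through the blocks from right to left, we obtain $v(0)\lesssim N^{-2^{-D-1}}$. Since $v(0)\ge M/\w\gtrsim N/\w$, this proves \eqref{e:goal2} and Theorem \ref{t:main}.

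\section{Appendix: background material}\label{s:apx}

\subsection{Widths and collars}\label{ss:width}
For extremal length, see \cite{Ahl}. The width of a family is the infimum of the areas of conformal metrics in which all its curves have length at least $1$. Width is subadditive. Pulling back metrics shows that the width of a family is at most $D$ times the width of its $P$-image.

On $\C\sm K_P$ we use the hyperbolic metric, which $\Psi$ identifies with $|d\zeta|/\Im\zeta$. The \emph{collar} of a curve is its hyperbolic $\frac1{10}$-neighborhood.

\begin{lem}\label{l:collar}
If a curve $\sigma\subset\C\sm K_P$ has hyperbolic length $B$, then the curves that meet $\sigma$ and leave its collar have width $\lesssim1+B$.
\end{lem}

For the proof, restrict the hyperbolic metric to the collar, which has area $\lesssim1+B$. The next statement is the Courant--Lebesgue lemma. It follows from the Cauchy--Schwarz inequality on concentric circles.

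\begin{lem}\label{l:osc}
Let $f$ be a continuous function of class $W^{1,2}$ on a round disk, obeying the maximum and minimum principles on concentric subdisks. Then the square of its oscillation on the concentric disk of half the radius is at most an absolute constant times its Dirichlet integral.
\end{lem}

Since $P$ is monic and centered, and $K_P$ is connected, the coefficients of $P$ and the set $\{y\le1\}$ are bounded in terms of $D$. By the Koebe theorem, $\mathrm{dist}(K_P,F_0)\ge c$.

\subsection{The quotient torus}\label{ss:torus}
See \cite{Hub,Pet}. Finitely many rays, and at least one, land at a repelling fixed point $a$. They are permuted with some rotation number $p/q$, and all have period $q$. The quotient of a punctured neighborhood of $a$ by $P$ is the torus $\C/(L\Z+2\pi i\Z)$, where $e^L=P'(a)$. One can choose $L$ so that the rays project to simple closed curves in the class $qL-2\pi ip$. Theorem \ref{t:ply} holds for this $L$.

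If $P:U_1\to U_0$ has degree one and $K^*=\{a\}$, then $U_0\sm\ol U_1$ embeds in the torus, and curves going around it have flat length at least $2\pi$. Hence $2\pi\,\mod(U_0\sm\ol U_1)\le\Re L$.

\subsection{PL maps and spokes}\label{ss:pl}
A \emph{PL map} \cite{DH} is a proper holomorphic map $U_1\to U_0$ between Jordan disks with $\ol U_1\subset U_0$. Its filled Julia set $K^*$ consists of the points that never leave $U_1$. Let $P:U_1\to U_0$ have degree $d\ge2$ and connected $K^*$. Write $U_n$ for the component of $P^{-n}(U_0)$ containing $K^*$. Then $P:U_{n+1}\sm K^*\to U_n\sm K^*$ is a $d$-fold covering.

By the Straightening Theorem \cite{DH}, near $K^*$ the map $P$ is quasiconformally conjugate to a degree $d$ polynomial. So the circle of prime ends of $\C\sm K^*$ has a coordinate $\vt\in\R/\Z$, oriented like the angles, in which $P$ is multiplication by $d$. Every spoke determines a prime end, hence a value of $\vt$. This assignment weakly preserves the cyclic order. Exactly $d$ preimages of a spoke are spokes, and their coordinates are distinct. All spokes in the closure of a wedge that is disjoint from $K^*$ have the same coordinate.

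A spoke of exact period $N$ has a coordinate of exact period $N$. Indeed, suppose that multiplication by $d^p$ fixes the coordinate. Then the spokes of the $P^p$-orbit land at one point, and the rest of $K^*$ lies in a single sector between them. The map $P^p$ rotates the germs of these sectors and preserves the one containing $K^*$. So it fixes each of these spokes.

\end{document}
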